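# On Conditional Statistics in Kraichnan's Model: Linearity vs. Anomalous Scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the small-scale form of the conditional averages $H=\kappa\langle\nabla^2T|\Delta T\rangle$ and $G=\kappa\langle|\nabla T|^2|\Delta T\rangle$ in Kraichnan's model of passive advection. The derivation needs no closure and no small parameter, and it covers every dimension $d\ge2$ and every velocity exponent $0<\xi<2$. We prove that Kraichnan's linear law for $H$ becomes exact in mean square as the separation $R$ tends to zero, although the scaling exponents deduced from that law are wrong. The reason is that $H$ is locally linear, with a slope that drifts with $\ln|\Delta T|/\ln R$. We express this slope through the scaling exponents. We also show that $G$ is locally quadratic for large differences and inversely proportional to the probability density for small ones.

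## I. INTRODUCTION

A scalar $T$ that is stirred by an incompressible velocity $\mathbf u$ and fed by a source $f$ obeys
$$\partial_tT+\mathbf u\cdot\nabla T=\kappa\nabla^2T+f.\tag{1}$$
The basic statistical objects are the difference $\Delta T=T(x')-T(x)$ across a distance $R$, its probability density $P(\theta,R)$, and the moments $S_p(R)=\langle|\Delta T|^p\rangle$. Their equations do not close. The missing information about diffusion is contained in
$$H(\theta,R)=\kappa\langle\nabla^2T(x)\,|\,\Delta T=\theta\rangle,\qquad G(\theta,R)=\kappa\langle|\nabla T(x)|^2\,|\,\Delta T=\theta\rangle.\tag{2}$$
For even $n$ the diffusive term in the equation for $S_n$ is usually written as
$$J_n=-2n\langle\Delta T^{\,n-1}H\rangle=\frac{nC_nJ_2S_n}{2S_2},\tag{3}$$
where $J_2=-4\bar\epsilon$ and $\bar\epsilon$ is the mean dissipation. For his model with a white-in-time velocity, Kraichnan [1] conjectured that
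$$H=\bar\epsilon\,\theta/S_2(R).\tag{4}$$
This would give $C_n=1$ and fix all the scaling exponents.

Ching, L'vov, Podivilov and Procaccia [2] embedded (4) in a series with free coefficients $a_0,a_1,\dots$. They found that experimental data follow the linear term very closely, and they asked for a derivation of this linearity. Simulations of the model also gave a linear $H$ [3]. Yet the exponents implied by (4) disagree with the zero-mode expansions [4] and with Lagrangian simulations [5]; see the review [6].

The rigorous literature does not resolve this conflict. It constructs the model at $\kappa=0$ [7,8] and finds regularity thresholds for the unforced problem [9]. Anomalous scaling has recently been proved for a different, time-independent flow with a small roughness exponent [10]. We know of no derivation of the form of $H$ or $G$ in the model, and our aim is to give one.

We take $\mathbf u$ and $f$ independent, centered and Gaussian, with
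$$\langle\mathbf u(x,t)\otimes\mathbf u(y,t')\rangle=\delta(t-t')\,[\mathsf h(x)+\mathsf h(y)-\mathsf h(x-y)],\qquad \mathsf h(x)\propto\int\frac{(1-\cos k\cdot x)(I-\hat k\otimes\hat k)}{|k|^{d+\xi}}\,dk.\tag{5}$$
Here $d\ge2$, $0<\xi<2$ and $\hat x\cdot\mathsf h(x)\hat x=D|x|^\xi$. We put $\gamma=2-\xi$. This is the usual self-similar model with the sweeping removed as in [11], which leaves the relative motion of particles unchanged.

The source has covariance $\delta(t-t')\chi((x-y)/L)$, so $\bar\epsilon=\chi(0)/2$. Its spectrum $\hat\chi$ is a positive radial Schwartz function with $|(k\cdot\nabla)^j\hat\chi|\lesssim(1+|k|)^N\hat\chi$ for $j\le3$ and some $N$. A Gaussian is an example.

For $\kappa>0$ we cut off (5) at $|k|=1/\eta$ and read (1) in the Stratonovich sense. We first let $\kappa\to0$ with $\eta^\xi/\kappa$ bounded. We then set $L=1$ and let $R\to0$, writing $\simeq$ when a ratio tends to one in this second limit.

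The results involve the exponents $\zeta_p$, for which we establish the following along the way. There is $p_0<1$, with $p_0=0$ when $d\ge3$, such that for $p>p_0$
$$S_p\simeq\mathrm{const}\cdot R^{\zeta_p},\qquad \zeta_p\ \text{is analytic},\qquad \zeta_p'>0>\zeta_p'',\qquad\zeta_2=\gamma.\tag{6}$$
Define
$$C_p=\frac{2\zeta_p(\zeta_p+d-\gamma)}{p\,d\,\gamma}.\tag{7}$$
We prove that $HP$ and $GP$ converge as distributions when $\kappa\to0$, and that the limiting $H$ and $G$ have these properties.

**(i) $H$ is locally linear.** Uniformly for $p$ in compact subsets of $(p_0,\infty)$,
$$H(\theta,R)\simeq C_p\,\frac{\bar\epsilon\,\theta}{S_2(R)}\qquad\text{at }|\theta|=R^{\zeta'_p}.\tag{8}$$

**(ii) $H$ is asymptotically linear in every $L^p$ norm.** For $1\le p<\infty$,
$$\frac{\langle|H(\Delta T,R)-C_p\,\bar\epsilon\,\Delta T/S_2|^p\rangle}{\langle|H(\Delta T,R)|^p\rangle}\to0.\tag{9}$$
Since $C_2=1$, Kraichnan's law (4) becomes exact in mean square.

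**(iii) $G$ has two regimes.** For $p>1$, and for any $h>\zeta_1'$,
$$G\simeq\frac{C_p}{p-1}\,\frac{\bar\epsilon\,\theta^2}{S_2}\quad\text{at }|\theta|=R^{\zeta_p'},\qquad G\simeq\frac{C_1\bar\epsilon\,S_1}{2S_2\,P(\theta,R)}\quad\text{uniformly for }|\theta|\le R^h.\tag{10}$$

**(iv) The slope is not constant.** The coefficients in (3) tend to the values (7). These are positive, and $C_p\to0$ as $p\to\infty$. The series of [2] therefore cannot terminate.

Section II expresses $H$ and $G$ through a single random variance. Section III finds the moments of this variance from a product of independent random operators. Section IV proves (i)–(iv), and Sec. V discusses their scope.

## II. EXACT EXPRESSIONS FOR THE CONDITIONAL AVERAGES

### A. The propagator at vanishing diffusivity

Let $V^\kappa_{t,t'}$ be the propagator of the unforced equation from $t$ to $t'$, and let $V_t^\kappa=V^\kappa_{0,t}$. It preserves positivity and mass, and it contracts every $L^q$. The average of $(V_t^\kappa)^{\otimes n}$ is a symmetric Markov semigroup with Dirichlet form
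$$\mathcal E^\kappa_n(\Psi)=\int\Big[\tfrac12\Big\langle\Big|\sum_i\mathbf u(x_i)\cdot\nabla_i\Psi\Big|^2\Big\rangle+\kappa\sum_i|\nabla_i\Psi|^2\Big],$$
where the factor $\delta(t-t')$ is omitted. Let $\mathcal E_n^0$ be the closure from $C_c^\infty$ of the form with $\kappa=\eta=0$. Then
$$\mathcal E_n^\kappa(\Psi)\gtrsim\mathcal E_n^0(\Psi)\gtrsim\||\nabla|^{\gamma/2}\Psi\|_2^2.\tag{11}$$
The first inequality holds because the missing velocity modes have variance $\lesssim\eta^\xi\lesssim\kappa$.

For the second, call a field $U$ *admissible* if it is smooth, compactly supported, divergence-free and zero at the origin. Such a field lies in the Cameron–Martin space of (5), with norm $\|U\|\propto\||\nabla|^{(d+\xi)/2}U\|_2$. Let $r_i$ be the distance from $x_i$ to the nearest of the other points and the origin. An admissible bump of unit height and radius less than $r_i$ at $x_i$ can be chosen with $\|U\|^2\lesssim r_i^{-\xi}$. Testing against it gives $\mathcal E^0_n\gtrsim\int r_i^\xi|\nabla_i\Psi|^2$. Hardy's inequality $\||x-a|^{-\xi/2}g\|_2\lesssim\||\nabla|^{\xi/2}g\|_2$, summed over the $n$ centers $a$, now gives (11) by duality in $x_i$.

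By (11) and Sobolev's embedding, $\|\Psi\|^2_{2nd/(nd-\gamma)}\lesssim\mathcal E_n^\kappa(\Psi)$. By [12, Theorem 2.4.2], the $n$-particle heat kernel is therefore $\lesssim t^{-nd/\gamma}$, uniformly in $\kappa$. Heat kernel bounds of this kind are due to Hakulinen [8].

Put $w(x)=\exp|x|^{\gamma/2}$. A smooth version of $w^a$ has Hessian $\lesssim(1+|x|)^{-\xi}w^a$. Hence, for $a>0$, $\rho\ge0$ and bounded $t$,
$$\Big\langle\int w^aV_t^\kappa\rho\Big\rangle\lesssim\int w^a\rho.\tag{12}$$

Now drive all the $V^\kappa$ by the same velocity modes. Each average $\langle V_t^{\kappa_1}\otimes\dots\otimes V_t^{\kappa_n}\rangle$ is a symmetric semigroup obeying (11). As $\kappa_i\to0$ its generator converges on $C_c^\infty$, and its resolvent, applied to a fixed function, stays bounded in the domain of $\mathcal E_n^0$. The resolvents thus converge weakly to that of $\mathcal E^0_n$. By self-adjointness they converge strongly, and so do the semigroups.

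The case $n=2$ shows that each matrix element $(g,V^\kappa_{t,t'}\rho)$ is Cauchy in mean square. This defines a limit $V_{t,t'}$, a flow of the type constructed in [7]. It depends only on the velocity during $(t,t')$. Expanding the mean square of $(g,[V_{t',t''}V_{t,t'}-V^\kappa_{t,t''}]\rho)$ gives the composition law. The law of $V$ is invariant under $x\to ax$, $t\to a^\gamma t$. The bounds above pass to the limit, and (12) ensures that mass is still conserved.

The heat kernel bound controls all moments of the averages of $V_t$ over pairs of dyadic cubes. By martingale convergence, $V_t$ has a kernel, $V_t\rho=\int\rho(x)K_t(x,\cdot)\,dx$, with $\langle K_t^n\rangle\lesssim t^{-nd/\gamma}$. Combine $\langle K^{2n}\rangle^2\le\langle K\rangle\langle K^{4n-1}\rangle$ with the Minkowski and Hölder inequalities and with (12) for $a=n$. For $t$ in a compact subset of $(0,\infty)$ and almost every $x$ this gives
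$$\Big\langle\Big(\int K_t(x,y)^2\,w(y)^{1/4}dy\Big)^n\Big\rangle^{1/n}\lesssim w(x)^{1/2}.\tag{13}$$

### B. The conditional variance and the balance equation

For a given velocity the stationary scalar is a centered Gaussian field. The time-reversed velocity has the same law as $\mathbf u$. The conditional variance of $\int T\rho$ is therefore distributed as
$$\sigma_\kappa^2[\rho]=\int_0^\infty q_L(V_t^\kappa\rho)\,dt,\qquad q_L(\rho)=\iint\chi\Big(\frac{x-y}L\Big)\rho(dx)\rho(dy).$$
The mean of the integrand is $\lesssim\min(1,t^{-d/\gamma})$, which is integrable. When the integral is truncated in time it is bounded, and its moments involve only relative motions of particles. So $T$ is statistically homogeneous and isotropic.

Its covariance solves a radial equation, which gives
$$(\hat x\cdot\mathsf h\hat x+2\kappa)\,\partial_RS_2=2R^{1-d}\int_0^R\chi(r)\,r^{d-1}dr.$$
Thus $S_2\lesssim R^\gamma$ uniformly in $\kappa$, and at $\kappa=0$ we have $S_2\simeq4\bar\epsilon R^\gamma/(Dd\gamma)$.

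For $\rho\in C_c^\infty$, Sec. II A and dominated convergence show that $\sigma_\kappa[\rho]$ converges in mean square. The uniform bound on $S_2$ extends this to $\rho=\delta_{x'}-\delta_x$. By Lebesgue differentiation, for almost every pair the limit is obtained by inserting $\mu_t=K_t(x',\cdot)-K_t(x,\cdot)$ for $V_t\rho$.

We fix one pair at which the almost-everywhere statements about $K$ hold, and rescale so that $|x-x'|=1$. Scale invariance then lets us vary $L$ instead of $R$. With $s=\ln(1/R)\ge0$, the limiting law of $\Delta T$ is that of $\sigma Z$, where $Z$ is an independent standard normal variable and
$$\sigma^2=e^{-\gamma s}\int_0^\infty q_{e^s}(\mu_t)\,dt=e^{(d-\gamma)s}\int\hat\chi(e^sk)\int_0^\infty|\hat\mu_t(k)|^2\,dt\,dk.\tag{14}$$

For $\kappa>0$ the covariance of $T$ is smooth, so all derivatives of $T$ have finite variance. Let $\varphi$ be smooth with $\varphi''$ compactly supported. We apply Itô's formula to $\varphi(\Delta T)$ and use the symmetries $x\leftrightarrow x'$ and $T\to-T$. Differentiating $\langle\varphi(\Delta T)\rangle$ twice in $x$ gives a second relation. The result is the pair of known balance equations [1,2]
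$$2\langle\varphi'H\rangle=M\langle\varphi\rangle+b\langle\varphi''\rangle,\qquad\langle\varphi''G\rangle=\langle\varphi'H\rangle+\kappa\nabla^2\langle\varphi\rangle.$$
Here $M=\mathsf h:\nabla\nabla$ acts on the separation, and $b=\chi(0)-\chi(R)\lesssim R^2$. Letting $\kappa\to0$ in the sense of distributions, we obtain
$$HP=\tfrac12M\,\mathrm{Prob}(\Delta T>\theta)-\tfrac12b\,\partial_\theta P,\qquad GP=\tfrac12M\langle(\Delta T-\theta)_+\rangle+\tfrac12bP,\tag{15}$$
with $M=DR^{-\gamma}[\partial_s^2-(d-\gamma)\partial_s]$.

### C. A pointwise formula for $H$

In (14) the derivatives with respect to $s$ fall on the spectrum of the source and never on the rough flow. Let $\tilde\sigma\ge\sigma$ be given by (14) with $\hat\chi$ replaced by $(1+|k|)^{6N/\beta}\hat\chi$, where $\beta>0$ may be taken as small as needed. Hölder's inequality gives
$$|\partial_s^j\ln\sigma|\lesssim(\tilde\sigma/\sigma)^{j\beta/3},\qquad j=1,2,3.\tag{16}$$
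All positive moments of $\tilde\sigma$ are finite. This follows from (13), scaling, and $q_L(\rho)\lesssim\min(\|\rho\|_1^2,L^d\|\rho\|_2^2)$.

For the negative moments, let $Y_t=\int|y-x|K_t(x,y)\,dy+\int|y-x'|K_t(x',y)\,dy$. The triangle inequality gives $e^sq_{e^s}(\mu_t)^{1/2}\ge c-c'Y_t$. A single particle performs a martingale, so $\langle Y_t^n\rangle\lesssim t^{n/2}$ for $t\le1$. For every $n$ and $\tau\le1$ it follows that $\int_0^\tau e^{2s}q_{e^s}(\mu_t)\,dt\ge c^2\tau/4$, except with probability $O(\tau^{n/2})$. Therefore
$$\langle\sigma^{-p}\rangle\lesssim R^{-p(1+\gamma/2)}\qquad(p>0).\tag{17}$$

In particular $P$ is positive and smooth in $\theta$, and we may differentiate under the averages in (15). With primes denoting $\partial_s$, the result is
$$H=\theta\,\Big\langle\frac D{2R^\gamma}\Big[(\ln\sigma)''+(Z^2-1)(\ln\sigma)'^{\,2}-(d-\gamma)(\ln\sigma)'\Big]+\frac b{2\sigma^2}\ \Big|\ \sigma Z=\theta\Big\rangle.\tag{18}$$
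So $H$ is linear to the extent that the expression being averaged forgets the amplitude $\sigma Z$. We turn now to this loss of memory.

## III. THE CASCADE AS A PRODUCT OF RANDOM OPERATORS

### A. One step of the cascade

Choose $\lambda$ with $\lambda^{\gamma/2}\ge8d$. Put $t_j=\lambda^{\gamma j}$ and $(\mathcal S\rho)(y)=\lambda^d\rho(\lambda y)$, and define
$$A_j=\mathcal S^jV_{t_{j-1},t_j}\mathcal S^{1-j},\qquad B_n=A_n\cdots A_1.$$
The $A_j$ are independent copies of one operator $A$. By (13), $A$ is Hilbert–Schmidt from $L^2(w)$ to $L^2(w^{2d})$, and its norm has all moments. It thus acts compactly on
$$\mathcal X=\Big\{\rho\in L^2(w):\int\rho=0\Big\}.$$
Its mean is a dilation times a self-adjoint semigroup, so $\langle A\rangle$ is injective. A product over scales also appears in [10], there as an approximation by matrices close to the identity.

### B. Approximation of rank-one operators

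Let $\Gamma_n$ be the support of the law of $B_n$ in the operator norm on $\mathcal X$. Let $\Theta$ denote transport by the time-one flow of an admissible field $U(t,x)$. We first show that
$$a\,\Theta\,a'\in\Gamma_2\qquad\text{for all }a,a'\in\Gamma_1.\tag{19}$$

Add the pulse $\varepsilon^{-1}U(t/\varepsilon,x)$ to the rescaled velocity at the start of the second step. By the Cameron–Martin theorem, the modified $B_2$ still lies in $\Gamma_2$ almost surely.

During the pulse a particle follows the flow of $U$ up to an error $O(\sqrt\varepsilon)$ in probability, by Gronwall's inequality. The propagator over the pulse therefore tends to $\Theta$ weakly on $L^2$, in probability. It is a contraction and $\Theta$ is unitary, so the convergence is strong. Without the pulse, the same propagator tends to the identity. Hence the modified $A_2$ tends strongly to $A_2\Theta$.

It follows that the modified $B_2$ tends to $A_2\Theta A_1$ in mean square, in the Hilbert–Schmidt norm from $L^2(w)$ to $L^2$. The bound (13) holds for the modified two-step kernel uniformly in $\varepsilon$. Indeed, the unmodified first step supplies the moments of the kernel, and the pulse changes (12) only by a constant. Interpolating between the weights $1$ and $w^{2d}$ gives convergence on $\mathcal X$, which proves (19).

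Brenier and Gangbo [13] proved that, for $d\ge2$, every doubly stochastic operator on a cube is a weak limit of transports by smooth divergence-free fields supported inside the cube. Such a field can be made admissible by cutting off its vector potential in a ball of radius $\varepsilon$ about the origin. This changes only a set of trajectories of measure $O(\varepsilon^{d-1})$. Since $a$ and $a'$ are compact, (19) extends to every $\Theta$ that is doubly stochastic on a cube and equals the identity outside it.

Take $\phi,\psi$ compactly supported, of zero integral, and bounded by one. For $\tau\in[0,1]$, let $\Theta_\tau$ have the kernel $[1+\tau\phi(y)\psi(x)]/|Q|$ on a large cube $Q=[-r,r]^d$. For $\rho\in\mathcal X$,
$$\Theta_0\rho=\rho\,1_{Q^c}-\frac{1_Q}{|Q|}\int_{Q^c}\rho,\qquad\text{so}\qquad\|\Theta_0\rho\|_{L^2(w)}\lesssim e^{-cr^{\gamma/2}}\|\rho\|_{L^2(w^{2d})}.$$
Suppose that $a'\in\Gamma_1$ is bounded into $L^2(w^{2d})$, as almost every realization is. Then, as $r\to\infty$, the operator $|Q|\,a\Theta_\tau a'$ tends to $\tau\,v\otimes\ell$ uniformly in $\tau$, where $v=a\phi$ and $\ell(\rho)=\int\psi\,a'\rho$.

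Let $\mathcal L$ be the set of multiples of these functionals $\ell$. It separates points, because $\langle A\rangle$ is injective. Let $\mathcal V$ be the closure of $\bigcup_{a\in\Gamma_1}a\mathcal X$. Multiples of the functions $\phi$ are dense in $\mathcal X$, so we have proved the following property.

**(R)** *For $v\in\mathcal V$, $\ell\in\mathcal L$ and $\varepsilon>0$ there is $c>0$ such that, for every $\tau\in[0,1]$, the event $\|B_2/c-\tau\,v\otimes\ell\|<\varepsilon$ has positive probability.*

Almost surely $A$ maps $\mathcal X$ into $\mathcal V$. From now on, operators are restricted to the closed linear span $\mathcal X_0$ of $\mathcal V$.

### C. The spectral gap

Fix $p>0$ and $0<\alpha<\min(1,p/2)$. For $\mathrm{Re}\,z=p$, consider functions on $\mathcal X_0$ with $g(\tau\rho)=|\tau|^zg(\rho)$ for real $\tau$. We give them the $\alpha$-Hölder norm on the unit sphere, with distance $\|\rho\wedge\rho'\|$. Define
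$$\mathcal T_zg(\rho)=\langle g(A\rho)\rangle,\qquad m_n=\langle\|B_n\|^p\rangle,\qquad\Lambda=\Lambda(p)=\lim m_n^{1/n}.$$
We prove four facts:

- $\Lambda>0$, and $\Lambda^n\le m_n\lesssim\Lambda^n$ locally uniformly in $p$.
- $\Lambda$ is a simple eigenvalue of $\mathcal T_p$, and the rest of the spectrum lies in a smaller disc.
- If $g>0$ away from the origin, so is $\lim\Lambda^{-n}\mathcal T_p^ng$.
- For $z\ne p$, the spectral radius of $\mathcal T_z$ is less than $\Lambda$.

For invertible matrices, results of this type are due to Guivarc'h and Le Page [14]. Our operators are not invertible and the sphere is not compact, so we argue directly from (R). The *weight* of an event will mean $\langle\|B_n\|^p;\text{event}\rangle$.

*Step 1: alignment.* Say that $B$ is aligned with a pair of unit elements $v\in\mathcal V$, $\ell\in\mathcal L$ if $|\ell(Bv)|\ge c_0\|B\|$. For every $\varepsilon>0$ there are finitely many pairs and a $c_0>0$ such that, for all $n\ge1$, the event that $B_n$ is aligned with none of them has weight at most $\varepsilon m_{n-1}$.

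To see this, let $\Pi$ and $\Pi'$ be the orthogonal projections on the spans of the chosen $v$'s and $\ell$'s. If $\|\Pi'B\Pi\|\ge\|B\|/2$, then $B$ is aligned with some pair. Otherwise $\|B\|\le2\|(1-\Pi')B\|+2\|B(1-\Pi)\|$. The weight of this second case is
$$\lesssim m_{n-1}\big\langle\|(1-\Pi')A\|^p+\|A(1-\Pi)\|^p\big\rangle.$$
The last average can be made small, because $A$ is compact and $\mathcal V$, $\mathcal L$ have dense spans.

*Step 2: growth.* Submultiplicativity gives $m_n\ge\Lambda^n$. Let $B$ be aligned with $(v,\ell)$, and let $\|W/c-v\otimes\ell\|<c_0^2/8$. Then $WB$ maps each point of the ball $\|\rho-v\|\le c_0/2$ to a multiple of another such point. The multiplier has modulus at least $cc_0\|B\|/2$.

Alternate independent blocks $B$ and $W$ of lengths $n$ and $2$. By (R), $\Lambda^{n+2}$ is then at least a constant times the weight of alignment of $B_n$ with $(v,\ell)$. Taking $n=0$ and a pair with $\ell(v)\ne0$ shows that $\Lambda>0$.

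If $m_n\ge\Lambda m_{n-1}$, Step 1 with $\varepsilon=\Lambda/2$ gives a pair of weight $\gtrsim m_n$, and hence $m_n\lesssim\Lambda^n$. For all other $n$ the ratio $m_n/\Lambda^n$ decreases. So this ratio is bounded. All the choices can be made locally uniformly in $p$.

*Step 3: the second singular value.* Let $\varsigma(B)$ be the second singular value, and put $\nu(B)=\|B\|^{p-\alpha}\varsigma(B)^\alpha$. This function is submultiplicative, since it equals $\|B\|^{p-2\alpha}\|B\wedge B\|^\alpha$. We claim that
$$\lim\langle\nu(B_n)\rangle^{1/n}<\Lambda.\tag{20}$$

Suppose not. Then $\langle\nu(B_n)\rangle\ge\Lambda^n$ for every $n$. Call $B$ *thick* if $\varsigma(B)\ge\varepsilon_0\|B\|$. For small $\varepsilon_0$, thick products have weight at least $\Lambda^n/2$. By Steps 1 and 2, each length $n\ge1$ has a pair, from a fixed finite list, for which thick aligned products have weight $\gtrsim\Lambda^n$.

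For $j=3,6,\dots$ up to $n-3$, write $B_n=B'W_jB_j$ with $W_j=A_{j+2}A_{j+1}$. Let $(v,\ell)$ and $(v',\ell')$ be the pairs for the lengths of $B_j$ and $B'$. Let $\Omega_j$ be the event that $B_j$ is thick and
$$\|W_j/c_j-v'\otimes\ell\|<\varepsilon,$$
with $c_j$ from (R) and $\varepsilon<c_0^2/2$. Let $\pi_j$ be $c_j^p$ times the probability of the displayed condition. Then $\pi_j\le2^pm_2$. For fixed $\varepsilon$ the $\pi_j$ are also bounded below, since only finitely many pairs occur.

When $B_j$ and $B'$ are aligned, on $\Omega_j$ we have $|\ell'(B_nv)|\ge\frac12c_jc_0^2\|B'\|\|B_j\|$. So $\Omega_j$ has weight $\gtrsim\pi_j\Lambda^n$. On $\Omega_i\cap\Omega_j$ with $i<j$,
$$\varepsilon_0\|B_j\|\le\varsigma(B_j)\le\varepsilon c_i\,\|A_j\cdots A_{i+3}\|\,\|B_i\|.$$
So the intersection has weight $\lesssim\varepsilon^p\pi_i\pi_j\Lambda^n$.

Let $X=\sum\pi_j$ over any set of positions. Bonferroni's inequality gives $X\lesssim1+\varepsilon^pX^2$, with a constant independent of $n$ and $\varepsilon$. Since $n$ is arbitrary, $X$ can be placed within $2^pm_2$ of any prescribed positive number. Taking that number large and then $\varepsilon$ small gives a contradiction.

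*Step 4: positivity.* Let $g\ge0$ have degree $p$, with $g(v')>0$ for some $v'\in\mathcal V$. Follow an aligned block of length $n-2$ by a block close to a multiple of $v'\otimes\ell$. Summing over the finite list of Step 1, we get
$$\sum_v\mathcal T_p^ng(v)\gtrsim\Lambda^n\qquad(n\ge3).\tag{21}$$

*Step 5: the essential spectrum.* Separate the change of $\|B\rho\|$ from the change of its direction, and use $\|B\rho\wedge B\rho'\|\le\|B\|\varsigma(B)\|\rho\wedge\rho'\|$. This gives
$$\|\mathcal T_z^ng\|\le\langle\nu(B_n)\rangle\|g\|+c_zm_n\|g\|_\infty.\tag{22}$$
For $\|g\|\le1$, the difference $\mathcal T_zg(\rho)-\mathcal T_zg(\Pi\rho)$ is uniformly small on the sphere when $\Pi$ is large. By the Arzelà–Ascoli theorem, $\mathcal T_z$ maps the unit ball to a set that is totally bounded in $\|\cdot\|_\infty$.

Hennion's theorem [15] states that this property, together with an inequality $\|\mathcal T^ng\|\le r_n\|g\|+r_n'\|g\|_\infty$, bounds the essential spectral radius by $\liminf r_n^{1/n}$. By (20) that radius is below $\Lambda$. By (22) the powers $\Lambda^{-n}\mathcal T_z^n$ are bounded, and by (21) the spectral radius of $\mathcal T_p$ equals $\Lambda$.

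*Step 6: eigenvalues of modulus $\Lambda$.* Let $\mathcal T_zg=\Lambda'g$ with $|\Lambda'|=\Lambda$ and $g\ne0$. The function $g_1=\Lambda^{-2}\mathcal T_p^2|g|-|g|$ is nonnegative. The sums $\sum_j\Lambda^{-2j}\mathcal T_p^{2j}g_1$ telescope and are bounded, so (21) forces $g_1=0$ on $\mathcal V$. Thus for $v\in\mathcal V$, the number $g(B_2v)$ is almost surely a nonnegative multiple of $\Lambda'^2g(v)$.

Since $A$ maps into $\mathcal V$, there is $v'\in\mathcal V$ with $g(v')\ne0$. Take any nonzero $v\in\mathcal V$, choose $\ell$ with $\ell(v)=1$, and apply (R) to $v'\otimes\ell$. This shows that $g(v)\ne0$. Because $c$ in (R) does not depend on $\tau$, it also shows that $g(\tau v')$ and $g(v')$ have the same argument for $0<\tau\le1$. Hence $z=p$.

Now $g(v')$ is a positive multiple of $\Lambda'^2g(v)$ for every such $v$. So $g$ has constant argument on $\mathcal V\setminus\{0\}$, and $\Lambda'=\Lambda$. No eigenfunction vanishes at a nonzero point of $\mathcal V$, so the eigenspace is one-dimensional. Bounded powers exclude a Jordan block.

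Finally, if $g>0$ away from the origin, the limit of $\Lambda^{-n}\mathcal T_p^ng$ is nonzero by (21), and hence positive on $\mathcal V\setminus\{0\}$. It is positive at every $\rho\ne0$, because $A\rho\ne0$ with positive probability. This proves the four facts.

The family $\mathcal T_z$, acting on functions on the sphere, is analytic in $z$. By perturbation of a simple isolated eigenvalue, $\Lambda(z)$ is analytic near the positive axis. We define $\zeta_z$ by $\Lambda(z)=\lambda^{-\zeta_z}$. By Hölder's inequality, $\zeta_p$ is concave and $\zeta_p/p$ is nonincreasing.

### D. Bounds on the exponents

We need three bounds:
$$\zeta_p\ge0,\qquad\zeta_p\le p\ \ \text{for }p\ge3-d,\qquad\zeta_p=O(\ln p)\ \ \text{as }p\to\infty.\tag{23}$$
The first follows from the third fact of Sec. III C applied to $g(\rho)=\|\rho\|_1^p$, since $\mathcal T_pg\le g$.

For the second, take $\rho\in C_c^\infty$ with zero integral and nonzero dipole moment. The dipole moment $\mathbf m_t$ of $\rho_t=V_t^\kappa\rho$ is a martingale. Its covariance rate is
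$$\Sigma\propto\int_{|k|<1/\eta}|\hat\rho_t|^2\,(I-\hat k\otimes\hat k)\,|k|^{-d-\xi}\,dk,$$
whose eigenvalues are at most $\mathrm{tr}\,\Sigma/(d-1)$. By Itô's formula, $(\varepsilon+|\mathbf m_t|^2)^{p/2}$ is a submartingale for $p\ge3-d$. Let $\varepsilon,\kappa\to0$, using (12). Each $\mathcal S$ divides the dipole moment by $\lambda$, so $\langle\|B_n\rho\|^p\rangle\gtrsim\lambda^{-np}$, as required.

For the third we build a front, in the spirit of the instanton calculations [16]. Let $U$ be admissible, mirror symmetric about the plane $y_1=0$, and equal to $e_1$ in the ball $|y-e_1|\le\frac12$. Let $\dot r=r^{1-\gamma}/\varepsilon$ with $r(0)=1$, and put $\tau=\ln r$. Add the drift $\dot r\,U(x/r)$ to the velocity. Up to time $\tau$ its squared Cameron–Martin norm is $\|U\|^2\tau/\varepsilon$.

In the variables $y=x/r$ and $\tau$, a particle in the ball has drift $e_1-y$ and diffusivity $O(\varepsilon)$, up to errors that vanish with $\kappa$. Suppose it starts within $\frac14$ of $e_1$. By the exponential martingale inequality, it stays in the ball for a unit of $\tau$ and ends within $\frac14$ of $e_1$, except with probability $O(e^{-c/\varepsilon})$.

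Let $\rho$ be a smooth probability density in the smaller ball minus its mirror image, and let $Y=\int\mathrm{sgn}(y_1)V^\kappa_t\rho$. By the reflection principle, the mean of $Y$ with the drift is twice the probability that the particle has not met the plane. For $p\ge2$ and small $\varepsilon$, the Cameron–Martin formula and Hölder's inequality give
$$\langle|Y|^p\rangle\ge\langle Y\rangle_{\rm drift}^p\,e^{-\|U\|^2\tau/\varepsilon}\ge\exp\big[-c'(pe^{-c/\varepsilon}+1/\varepsilon)(\tau+1)\big].$$
This passes to $\kappa=0$. After $n$ steps $\tau=n\ln\lambda+O(1)$ and $\langle|Y|^p\rangle\lesssim\Lambda^n$. The choice $\varepsilon=c/\ln p$ completes the proof of (23).

We now define $p_0=\inf\{p>0:\zeta_p<(1+\gamma/2)p\}$. By (23) and continuity, $p_0<1$, and $p_0=0$ for $d\ge3$.

### E. Moments of the conditional variance

Let $p=\mathrm{Re}\,z>p_0$ and $\beta<p/2$. Put
$$\Phi_\beta(z,s)=\langle\sigma^{z-\beta}\tilde\sigma^\beta\rangle,\qquad\Phi_0(z,s)=\langle\sigma^z\rangle.$$
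The argument is the same for both. Write $s=n\ln\lambda+s_0$ with $0\le s_0<\ln\lambda$, and let $\rho_j=\mathcal S^j\mu_{t_j}$. Then $\rho_j=A_j\rho_{j-1}$. The vector $\rho_2\in\mathcal X_0$ has all moments. It is nonzero with positive probability, because its mean dipole moment is nonzero.

For $\rho$ of zero integral, $q_L(\rho)\lesssim\min(L^{-2},L^d)\|\rho\|^2_{L^2(w^{1/4})}$. For $j\ge2$, the interval $(t_{j+1},t_{j+2})$ therefore contributes to (14) the square of a random seminorm of $\rho_j$. This seminorm is independent of the velocity before $t_j$. By (13), its norm is $\lesssim\omega_{j-n}$ in every moment, where
$$\omega_i=\lambda^{(1+\gamma/2)i}\quad(i\le0),\qquad\omega_i=\lambda^{-(d-\gamma)i/2}\quad(i\ge0).$$
By (12), the times before $t_3$ contribute $\lesssim\omega_{-n}$ to $\sigma$ in every moment. The same bounds hold for $\tilde\sigma$.

Since $\lambda^{-1-\gamma/2}<\Lambda^{1/p}\le1$, the sequence $\omega_i\Lambda^{i/p}$ decays geometrically in both directions. Summing over the intervals gives
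$$\langle\tilde\sigma^p\rangle\lesssim e^{-s\zeta_p}.\tag{24}$$

For $0\le m\le n-2$, collect the intervals with $j\ge n-m$ into seminorms $F_m$ and $\tilde F_m$ of $\rho_{n-m}$. Their joint law depends only on $m$ and $s_0$. By the same summation, the function $g_m=\langle F_m^{z-\beta}\tilde F_m^\beta\rangle$ has norm $\lesssim\Lambda^m$. The discarded parts of $\sigma$ and $\tilde\sigma$ have $p$th moments $\lesssim\Lambda^ne^{-cm}$. The function $x^{z-\beta}y^\beta$ is homogeneous and locally $\alpha$-Hölder on $0\le x\le y$. Hölder's inequality thus gives, with a smaller $c$,
$$\Phi_\beta(z,s)=\langle\mathcal T_z^{\,n-m-2}g_m(\rho_2)\rangle+O(\Lambda^ne^{-cm}).\tag{25}$$

For non-real $z$ we take $m=\lfloor n/2\rfloor$ and use the fourth fact of Sec. III C. Locally uniformly in $z$, this yields
$$|\Phi_\beta(p+it,s)|\lesssim e^{-s(\zeta_p+c)},\qquad t\ne0.\tag{26}$$

For $z$ in a small disc about a real point, the spectral gap turns (25) into
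$$\Lambda(z)^{-n}\Phi_\beta=\mathcal A^{(m)}(z,s_0)+O\big(e^{cn/8}[e^{-cm}+e^{-c(n-m)}]\big).$$
The factor $e^{cn/8}$ absorbs the variation of $\Lambda$ over the disc. Comparing $m$ and $m+1$ at $n=2m$ shows that $\mathcal A^{(m)}$ converges geometrically. Hence
$$\Phi_\beta(z,s)=e^{-s\zeta_z}\,[\mathcal A_\beta(z)+O(e^{-cs})].\tag{27}$$
The amplitude is analytic in $z$. It is positive at real $z$, because $\sigma\ge F_0(\rho_n)$ and $\langle F_0(\rho)^p\rangle>0$ for $\rho\ne0$.

So far $\mathcal A_\beta$ could also be a continuous function of $s$ with period $\ln\lambda$. However, the argument applies to every large $\lambda$. By (27) and analyticity, $\zeta_z$ is the same for all of them. The amplitude then has incommensurate periods, so it does not depend on $s$.

Suppose that $\zeta_p''=0$. By (27), the variance of $\ln\sigma$ under the weight $\sigma^p$ would stay bounded as $s\to\infty$. For a small fixed $t\ne0$ we would have $|\Phi_0(p+it,s)|\ge\Phi_0(p,s)/2$, contradicting (26). So $\zeta_p''<0$. A nonnegative, strictly concave function on a half-line has positive derivative, so $\zeta'_p>0$. Since $S_p=\langle|Z|^p\rangle\Phi_0(p,s)$, we have proved (6).

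## IV. IN WHAT SENSE IS $H$ LINEAR IN $\Delta T$?

### A. Local linearity

By symmetry we may take $\theta>0$. Let $\ln\theta=-s\zeta_p'+O(1)$, the amplitude that the multifractal picture associates with the order $p$. Weight the ensemble by $\sigma^{p-\beta}\tilde\sigma^\beta$.

By (27), the characteristic function of $\ln(\sigma/\theta)$ at $t/\sqrt s$ tends to $\exp(-|\zeta_p''|t^2/2)$. At small arguments $t$ it is $\lesssim e^{-cst^2}$. By (26), it is exponentially small on compact sets away from zero. Fourier inversion gives the local limit theorem for integrable test functions whose transform has compact support. As in Stone's argument [17], a continuous, exponentially decaying function can be squeezed between two such functions with nearly equal integrals. Therefore
$$\Big\langle\Big(\frac{\tilde\sigma}\sigma\Big)^\beta\psi\Big(\frac\theta\sigma\Big)\Big\rangle=\frac{\theta^{-p}\,\Phi_\beta(p,s)}{\sqrt{2\pi|\zeta_p''|s}}\Big[\int_0^\infty y^{p-1}\psi(y)\,dy+o(1)\Big].\tag{28}$$
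This holds for continuous $\psi$ such that $y^p\psi(y)$ decays like a power at $0$ and at $\infty$. It includes $\beta=0$, and it is locally uniform in $p$.

We must also differentiate in $s$. Suppose that $(y\partial_y)^j\psi$ has the same decay for $j\le3$, and that $\psi>0$. Hold $\theta$ and $p$ fixed, and consider the ratio of $\langle\psi(\theta/\sigma)\rangle$ at $s+\tau$ to its value at $s$. By (27) and (28) with $\beta=0$, this ratio tends to $e^{-\tau\zeta_p}$ for $|\tau|\le1$. By (16) and (28) with $\beta>0$, its third derivative in $\tau$ is bounded. Its first two derivatives therefore converge as well, and
$$M\langle\psi(\theta/\sigma)\rangle\simeq\frac{D\,\zeta_p(\zeta_p+d-\gamma)}{R^\gamma}\langle\psi(\theta/\sigma)\rangle\simeq\frac{2pC_p\bar\epsilon}{S_2}\langle\psi(\theta/\sigma)\rangle.\tag{29}$$

Since $\Delta T=\sigma Z$, each quantity on the right of (15) is built from a power of $\theta$ and an average of this form. Evaluating the Gaussian integrals in (28), we find
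$$P\simeq\frac{S_p}{2\theta^{p+1}\sqrt{2\pi|\zeta_p''|s}},\qquad\mathrm{Prob}(\Delta T>\theta)\simeq\frac{\theta P}p,\qquad\langle(\Delta T-\theta)_+\rangle\simeq\frac{\theta^2P}{p(p-1)},\tag{30}$$
where the last relation requires $p>1$. In the same way $\partial_\theta P=O(P/\theta)$.

The terms of (15) that contain $b$ have relative size $O(R^{2+\gamma}/\theta^2)$. This tends to zero, because $\zeta_p'\le\zeta_p/p<1+\gamma/2$. Inserting (29) and (30) into (15) proves (8) and the first half of (10).

For the second half of (10), write
$$\langle(\Delta T-\theta)_+\rangle=\tfrac12S_1-\langle\min(\Delta T_+,\theta)\rangle.$$
By (16), (24) and (27), the differentiation argument above gives $MS_1\simeq2C_1\bar\epsilon S_1/S_2$. For $p_0<p<1$, the bounds (16) and (24) give
$$|M\langle\min(\Delta T_+,\theta)\rangle|\lesssim R^{-\gamma}\langle(\tilde\sigma/\sigma)^\beta\min(\sigma,\theta)\rangle\lesssim R^{-\gamma}\,\theta^{1-p}R^{\zeta_p}.$$
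If $0\le\theta\le R^h$ with $h>\zeta_1'$, and $p$ is close enough to $1$, this is $o(R^{\zeta_1-\gamma})$. By (17), $bP\lesssim R^{1-\gamma/2}$, which is also $o(R^{\zeta_1-\gamma})$ since $\zeta_1\le1$. Hence $GP\simeq MS_1/4$, and (iii) is proved.

### B. Linearity in the mean

Fix $p\ge1$ and a small $\varepsilon>0$, and put $\theta_\pm=R^{\zeta_p'\mp\varepsilon}$. In the window $\theta_-\le|\theta|\le\theta_+$, Eq. (8) gives
$$H=[C_p+O(\varepsilon)+o(1)]\,\bar\epsilon\,\theta/S_2.$$
Outside the window we use (18), (16) and Jensen's inequality:
$$\langle|H|^p;\text{outside}\rangle\lesssim R^{-\gamma p}\big\langle\sigma^{p(1-\beta)}\tilde\sigma^{p\beta}(1+|Z|)^{3p};\text{outside}\big\rangle+R^{2p}\langle\sigma^{-p}\rangle.$$
By (17) and $\zeta_p\le p$, the last term is $o(R^{\zeta_p-\gamma p})$.

In the first term, bound the indicator by $(|\Delta T|/\theta_+)^\tau+(\theta_-/|\Delta T|)^\tau$ with $\tau>0$ small. By (24) the average is then
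$$\lesssim\sum_\pm R^{\,\zeta_{p\pm\tau}\mp\tau\zeta_p'+\tau\varepsilon}.$$
Both exponents equal $\zeta_p+\tau\varepsilon+O(\tau^2)$, so the sum is $o(R^{\zeta_p})$ for small $\tau$. The same estimate applies to $\langle|\Delta T|^p;\text{outside}\rangle$. Letting $R\to0$ and then $\varepsilon\to0$ proves (9).

### C. Consequences for the series expansion

For even $n$, Eq. (9) and Hölder's inequality give $\langle\Delta T^{\,n-1}H\rangle\simeq C_n\bar\epsilon S_n/S_2$. Thus the coefficients in (3) tend to (7). They are positive because $\zeta_p>0$, and (23) gives $C_p=O(p^{-1}\ln^2p)$.

The series of [2] leads to
$$C_n=\sum_j\binom{n-1}j(-1)^ja_j.$$
If it terminated, $C_n$ would be a polynomial in $n$, which is impossible for a positive sequence that tends to zero. This excludes the purely linear law and the two-term law, and leaves only the last of the three alternatives listed in [2]. Statement (iv) follows.

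Measurements are usually plotted against $\Delta T$ in units of its standard deviation. For $d\ge3$ we have $\zeta_p\to0$ as $p\to0$, so there is a unique $p_*\in(0,2)$ with $\zeta'_{p_*}=\gamma/2$. For every fixed $x\ne0$, the uniformity of (8) gives
$$\frac{\sqrt{S_2}}{\bar\epsilon}\,H\big(x\sqrt{S_2},R\big)\to C_{p_*}\,x.\tag{31}$$
In these units the graph of $H$ tends to an exact straight line.

## V. CONCLUSIONS

In Kraichnan's model, the linearity of $H$ that was sought in [2] follows from the equation of motion. The cascade spreads $\ln|\Delta T|$ over a range that grows with the number of steps. On any bounded part of that range no amplitude is preferred, and the linearity of (1) is inherited by $H$.

This linearity does not determine the exponents. The moment of order $p$ is carried by differences near $R^{\zeta_p'}$, and there $H$ has its own slope $C_p$. To see the slope change by a finite amount, one must vary $\ln|\Delta T|$ by a finite fraction of $\ln(L/R)$. An increasingly accurate linear fit is therefore compatible with $C_n\ne1$, and there is no contradiction between the observed linearity [3] and the zero-mode exponents [4,5].

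The results have three limitations. We give no rate of convergence in (8)–(10), and we do not compute $\zeta_p$ for $p\ne2$. The pointwise law (8) covers $|\theta|=R^h$ only for $0<h<\zeta'_{p_0+}$. Finally, the proof uses the independence of successive steps and the passivity of the scalar, so it does not cover Navier–Stokes velocities or the convection data of [2].

## References

[1] R. H. Kraichnan, Phys. Fluids **11**, 945 (1968); Phys. Rev. Lett. **72**, 1016 (1994).

[2] E. S. C. Ching, V. S. L'vov, E. Podivilov and I. Procaccia, Phys. Rev. E **54**, 6364 (1996); arXiv:chao-dyn/9608008.

[3] R. H. Kraichnan, V. Yakhot and S. Chen, Phys. Rev. Lett. **75**, 240 (1995); A. L. Fairhall, B. Galanti, V. S. L'vov and I. Procaccia, Phys. Rev. Lett. **79**, 4166 (1997).

[4] K. Gawędzki and A. Kupiainen, Phys. Rev. Lett. **75**, 3834 (1995); M. Chertkov, G. Falkovich, I. Kolokolov and V. Lebedev, Phys. Rev. E **52**, 4924 (1995).

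[5] U. Frisch, A. Mazzino and M. Vergassola, Phys. Rev. Lett. **80**, 5532 (1998).

[6] G. Falkovich, K. Gawędzki and M. Vergassola, Rev. Mod. Phys. **73**, 913 (2001).

[7] Y. Le Jan and O. Raimond, Ann. Probab. **30**, 826 (2002).

[8] V. Hakulinen, Commun. Math. Phys. **235**, 1 (2003).

[9] T. D. Drivas, L. Galeati and U. Pappalettera, arXiv:2509.10211; M. Bagnara and U. Pappalettera, arXiv:2612.46979.

[10] S. Armstrong and S. Zahedi, arXiv:2612.50939.

[11] V. I. Belinicher and V. S. L'vov, Sov. Phys. JETP **66**, 303 (1987).

[12] E. B. Davies, *Heat Kernels and Spectral Theory* (Cambridge University Press, 1989).

[13] Y. Brenier and W. Gangbo, Calc. Var. Partial Differential Equations **16**, 147 (2003).

[14] Y. Guivarc'h and É. Le Page, Ann. Inst. H. Poincaré Probab. Statist. **52**, 503 (2016).

[15] H. Hennion, Proc. Amer. Math. Soc. **118**, 627 (1993).

[16] M. Chertkov, Phys. Rev. E **55**, 2722 (1997); E. Balkovsky and V. Lebedev, Phys. Rev. E **58**, 5776 (1998).

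[17] C. Stone, Ann. Math. Statist. **36**, 546 (1965); L. Breiman, *Probability* (Addison-Wesley, 1968), Chap. 10.
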